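\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Gc}{\check G}
\newcommand{\gc}{\check{\mathfrak g}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bV}{\mathbf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\lh}{\overleftarrow h}
\newcommand{\rh}{\overrightarrow h}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Gr}{Gr}
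\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\str}{str}

\title{Arithmetic volumes of special cycles on Shtukas and Hessians on the dual variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a higher Gross--Zagier type formula over function fields that is uniform in the group, the special cycle and the modification type. It writes the arithmetic volume as a sum over the fixed points of the Langlands parameter on the spectrum of the Plancherel algebra, provided these points are non-degenerate. Each term is a derivative, in the direction of a Hessian, of the square root of the $L$-function of the tangent space. This confirms a prediction of Wang--Wei. As an application, we express heights of middle-dimensional special cycles of tempered homogeneous spaces as higher derivatives of $L$-functions at $s=1$.
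\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Intersection numbers on moduli of Shtukas with $r$ legs tend to be $r$-th derivatives of $L$-functions. Heegner--Drinfeld and Rankin--Selberg cycles give central derivatives \cite{YZ,LW,W1}. Tautological classes give derivatives of the zeta function of the curve \cite{FYZ,WW}. The diagonal gives derivatives of the adjoint $L$-function \cite{W2}. Each of these formulas has its own proof. It rests either on a comparison of relative trace formulas or on an explicit description of the cohomology group on which a trace is taken.

Wang and Wei observed that the eigenweights in their volume formula are the eigenvalues of a Hessian on the dual Hamiltonian variety of \cite{BZSV}. They predicted that such Hessians govern the intersection numbers of special cycles in general \cite[\S4.2]{WW}. We prove a formula of this kind. Central and non-central derivatives come from the same argument, and no description of the cohomology is needed.

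\subsection{Main result}

\subsubsection{The Plancherel algebra}
Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$, with Weil group $W$, and put $k=\overline{\mathbb Q}_\ell$. Fix a homomorphism $H\to G$ of split connected reductive groups and a representation $Y$ of $H$, and set $\cX=[Y/H]$. If $H\subset G$, then $\cX=[X/G]$ for $X=G\times^HY$. In characteristic zero, every smooth affine spherical variety has this form.

The \emph{Plancherel algebra} of $\cX$ is a graded $k[\hbar]$-algebra with an action of the dual group $\Gc$,
\[
A=\bigoplus_{V\in\operatorname{Irr}(\Gc)}V\otimes A(V).
\]
Elements of $A(V)$ are local models of special cycles of modification type $V$; see \S\ref{sec:local}. The scheme $M=\Spec A/\hbar A$ is Poisson. For suitable spherical $X$, the local conjecture of \cite{BZSV} identifies $M$ with the hyperspherical dual of $X$.

Let $\sigma:W\to\Gc(k)$ be a semisimple parameter. We let $W$ act on the degree $d$ part of $A$ through $\sigma$ and the Tate twist $(-d/2)$. A \emph{Hamiltonian} is a $W$-invariant element of $A(1)$. The basic example is $v\otimes a$, where $v\in V^\sigma$ and $a\in A(V)$ has degree $2$.

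\subsubsection{Arithmetic volumes}
To Hamiltonians $h_1,\dots,h_r$ we attach a number $\vol(h_1,\dots,h_r)$ in each of two settings. Precise definitions are in \S\ref{sec:geomtraces}.
\begin{itemize}
\item[(S)] Here $H\subset G$, $Y=0$, and $f$ is an eigenform with parameter $\sigma$. For $h_i=v_i\otimes a_i$, the $a_i$ define a cycle on $\Sht_H$ with $r$ legs. The volume is its pairing with the class $f\otimes v_1\otimes\dots\otimes v_r$ in the compactly supported intersection cohomology of $\Sht_G$.
\item[(P)] Here $\cX$ is arbitrary and $\LL$ is a Hecke eigensheaf on $\Bun_G$ with parameter $\sigma$. Each $h_i$ acts on $H^*_c(\operatorname{Map}(C,\cX),\LL)$. The volume is the trace of Frobenius composed with these operators.
\end{itemize}
In both settings the volume for $r=0$ is the period. The volumes of \cite{WW} are the case of (P) in which $G$ is trivial and $Y=0$.

\subsubsection{Main result: the Hessian formula}
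Let $M^\sigma\subset M$ be the fixed scheme of $W$. For $x\in M^\sigma(k)$, the Poisson bracket gives an alternating form on the local system $(\m_x/\m_x^2)(1)$. Let $N_x$ be its radical and $\sT_x$ the quotient by $N_x$. Thus $\sT_x$ is the tangent space to the symplectic leaf through $x$.

\begin{defn}\label{def:regular}
The parameter $\sigma$ is \emph{regular} if $M^\sigma$ is finite and reduced, each $\sT_x$ has finite rank, and Frobenius has no eigenvalue $1$ on $H^0(C,N_x)\oplus H^1(C,N_x)$ for any $x\in M^\sigma$.
\end{defn}

If $G$ is semisimple, $H\subset G$, and $M$ is smooth and symplectic, then every irreducible $\sigma$ is regular (Lemma \ref{lem:smooth}).

Let $F$ denote geometric Frobenius. For a degree-preserving isometry $\gamma$ of $H^*(C,\sT_x)$, put
\[
L_x(\gamma)=\prod_{i=0}^2\det\bigl(1-F\gamma\mid H^i(C,\sT_x)\bigr)^{(-1)^{i+1}}.
\]
For instance, if $E$ is an infinitesimal symplectic endomorphism of $\sT_x$ with generalized eigenspaces $\sT_{x,\epsilon}$, then $L_x(e^{tE})=\prod_\epsilon L(-\epsilon t/\log q,\sT_{x,\epsilon})$. As a formal function near $\gamma=1$, the function $L_x$ is a square (\S\ref{sec:weyl}). We fix a square root.

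For regular $\sigma$, every Hamiltonian $h$ vanishes to second order at $x$. So $\{h,-\}$ induces an endomorphism $E_x(h)$ of $\sT_x$, the \emph{Hessian} of $h$. Let $b_x(h)$ be the coefficient of $\hbar$ when the quadratic part of $h$ is written in symmetric order; see \eqref{eq:taylor}.

\begin{thm}\label{thm:hessian}
Suppose that $\sigma$ is regular. In each of the settings \textup{(S)} and \textup{(P)} there are constants $c_x$, $x\in M^\sigma$, such that for all $r\ge0$ and all Hamiltonians $h_1,\dots,h_r$,
\begin{equation}\label{eq:main}
\vol(h_1,\dots,h_r)=\sum_{x\in M^\sigma}c_x\,
\frac{\partial^r}{\partial t_1\cdots\partial t_r}\Big|_{t=0}
\Bigl(e^{(2-2g)\sum_ib_x(h_i)t_i}\,
\sqrt{L_x}\bigl(e^{t_1E_x(h_1)}\cdots e^{t_rE_x(h_r)}\bigr)\Bigr).
\end{equation}
\end{thm}

The Hessians need not commute, and $L_x(1)$ may vanish to any order. If there is a single fixed point and $L_x(1)\ne0$, then the case $r=0$ gives $c_x$, so that \eqref{eq:main} computes every volume from the period. We also show that the isotypic classes of all special cycles, in all degrees, depend on at most $|M^\sigma|$ constants (Theorem \ref{thm:general}).

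\subsubsection{Main result: middle-dimensional cycles}\label{sec:intromid}
The next theorem requires neither sphericity nor any knowledge of $M$. Consider setting (S) with $G$ semisimple. Call $G/H$ \emph{tempered} if
\begin{equation}\label{eq:tempered}
\dim\Gr_G^\mu\ge2\dim\Gr_H^\mu\qquad\text{for every coweight $\mu$ of $H$.}
\end{equation}
Let $V$ be irreducible. An element $a\in A(V)$ of degree $0$ defines a cycle of middle dimension in the fibers of $\Sht_G\to C^r$. Call $a$ \emph{non-degenerate} if there is $a'\in A(V^*)$ of degree $0$ such that $aa'$ is non-zero on the invariant line of $V\otimes V^*$. For example, let $\mu$ be minuscule for $G$, with equality in \eqref{eq:tempered}. Then the fundamental class of $\Gr_H^\mu$ is non-degenerate whenever its self-intersection number in $\Gr_G^\mu$ is non-zero (\S\ref{sec:exmid}).

Fix a non-degenerate invariant form $\kappa$ on $\gc$. It determines a linear combination $y$ of first Chern classes of determinant line bundles (\S\ref{sec:moment}). For $v\in V^\sigma$, put $f_v=f\otimes v^{\otimes r}$ and
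\[
\vol_r=\int_{\Sht_H}f_v\cdot a^{\boxtimes r}\cdot y_1\cdots y_r,\qquad
\deg_r=\int_{\text{a geometric fiber of }\Sht_H\to C^r}f_v\cdot a^{\boxtimes r}.
\]

\begin{thm}\label{thm:middle}
Suppose that $G/H$ is tempered, $a$ is non-degenerate, $\sigma$ is irreducible, and $V^\sigma$ is a line spanned by $v$. Let $\lambda\in(V^*)^\sigma$ satisfy $\langle\lambda,v\rangle=1$. Define $E\in\operatorname{End}(\gc)$ by
\[
\kappa(Z,EZ')=\langle\lambda,ZZ'v\rangle,
\]
and let $\gc_\epsilon\subset\gc_\sigma$ be its generalized eigenspaces. There is a constant $\beta$, independent of $r$ and $f$, such that for all $r\ge0$,
\[
\vol_r=\deg_r\cdot\Bigl(\frac{-1}{\log q}\frac d{ds}\Bigr)^r\Big|_{s=0}
\Bigl(q^{(g-1)\beta s}\prod_\epsilon\frac{L(1+\epsilon s,\gc_\epsilon)}{L(1,\gc_\epsilon)}\Bigr).
\]
\end{thm}

For the diagonal $H\subset H\times H$, this is the proportionality in \cite{W2}, apart from the value of $\beta$. In \S\ref{sec:exmid} we obtain new formulas involving the exterior square $L$-function, the standard $L$-function of an odd orthogonal parameter, and the degree $26$ $L$-function of an $F_4$-parameter.

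\begin{remark}
Everything here is unramified. We do not prove the local conjecture of \cite{BZSV}, so for a general $X$ regularity remains a hypothesis in Theorem \ref{thm:hessian}. Nor do we evaluate the constants $c_x$. When $L_x(1)\neq0$, that is the problem of evaluating the period itself, which is the subject of the numerical conjecture of \cite{BZSV}.
\end{remark}

\subsection{New ingredients}
The first ingredient is a commutator relation for arbitrary special correspondences (Theorem \ref{thm:comm}). A relation of this form is conjectured in \cite[Conjecture 4.45]{LW}. It is proved there under an additional assumption, and in \cite[\S3]{WW} when $X$ is a point and one representation is trivial. We use the familiar fusion argument for commutativity, as in \cite{BFN}, and then identify the commutator by deforming the curve to its tangent line.

The second ingredient is an algebraic theorem: the commutator relation, fusion and partial Frobenius together force \eqref{eq:main}. In the Clifford algebra case, Yun and Zhang characterized special cycle classes by commutators and partial Frobenius; see the account in \cite[\S3]{LW}. Our weight filtration is modeled on the Ran and augmentation filtrations of \cite{FYZ,WW}. It is placed on an algebra of operators rather than on cohomology, which is why no Atiyah--Bott formula is needed. The last step is the classical computation of twisted traces on a Weyl algebra.

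\subsection{Notations}
We fix $q^{1/2}\in k$. Cohomology is taken over $\overline{\mathbb F}_q$, where we trivialize $k(1)$, so that Tate twists affect only Frobenius. The class of a point is $\xi\in H^2(C)$. We identify representations of $W$ with Weil local systems on $C$.

We follow the sign conventions of \cite[\S2]{LW}. The operation $\langle d\rangle$ is $[d](d/2)$ together with a change of parity by $d$, so it produces no Koszul signs. The Satake sheaf $\IC_V$ of an irreducible $V$ is $k\langle n\rangle$ on its open orbit, of dimension $n$. A parameter is \emph{irreducible} if its image lies in no proper parabolic subgroup.

\section{General formalism}

In this section we construct an algebra of operators from $A$ and show that both kinds of volume come from twisted traces on it. The main result is Theorem \ref{thm:general}.

\subsection{Local correspondences}\label{sec:local}
Let $\mathcal C\to S$ be a smooth curve with sections $x_1,\dots,x_r$. Let $L^+\cX\to S$ classify an $H$-bundle on the formal neighborhood of the $x_i$, together with a section of the associated bundle with fiber $Y$. Let $\Hk_\cX$ classify modifications of $H$-bundles at the $x_i$, together with a section that is regular for both bundles. The two projections $\lh,\rh:\Hk_\cX\to L^+\cX$ are projective on each bounded closed substack. As usual, we work with jets of sufficiently large finite order. Then $L^+\cX$ is smooth over $S$, and the order does not affect the groups below.

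For $\bV\in\Rep(\Gc^r)$, write $\IC_\bV$ also for the $*$-pullback to $\Hk_\cX$ of the Satake sheaf of $G$. A \emph{correspondence of degree $d$ with kernel $\bV$} is a morphism
\[
\lh_!(\IC_\bV|_Z)\longrightarrow k\langle d\rangle,
\]
where $Z\subset\Hk_\cX$ is closed and bounded. We identify correspondences that agree after enlarging $Z$. To compose two correspondences, restrict the convolution of their kernels to the iterated Hecke stack of $\cX$, apply the second, and then apply the first.

Let $A(V)$ be the graded space of correspondences with kernel $V$ for the curve $[\mathbb A^1/\Gm]\to\mathbb B\Gm$ with its zero section. Let $\hbar$ be the first Chern class of the tangent line at that section. Composition makes $A$ an associative algebra. This is the loop-equivariant Plancherel algebra of \cite[\S8]{BZSV}, with no normalizing twist. For trivial $G$ it is a quantized Coulomb branch in the sense of \cite{BFN}.

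The automorphism group of the pointed formal disc is an extension of $\Gm$ by a pro-unipotent group. Hence each $a\in A(V)$ gives a correspondence for every pointed curve, and $\hbar$ becomes the first Chern class of the tangent line. We write $a_i$ for $a$ placed at the section $x_i$.

\begin{lemma}\label{lem:pure}
The module $A(V)$ has no $\hbar$-torsion. Its elements are even and are defined over $\Fq$.
\end{lemma}

\begin{proof}
We may assume that $V$ is irreducible. Then $\IC_V$ is a summand of the direct image of $k\langle n\rangle$ from a Bott--Samelson variety, and the fibers of this resolution are paved by affine spaces over $\Fq$ \cite{dCHL}. Choose an Iwahori subgroup of $H$ that maps into the one of $G$. Pull the resolution back to a bounded part of $\Hk_\cX$, and trivialize the left bundle.

Over an Iwahori orbit in $\Gr_H$, the result is a vector bundle over the product of the orbit with a fiber of the resolution. So the whole space is paved by affine spaces stable under $T_H\times\Gm$, where $T_H$ is the maximal torus. Its equivariant Borel--Moore homology is therefore free on cycle classes defined over $\Fq$. The module $A(V)$ is a filtered colimit of summands of these groups.
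\end{proof}

\subsection{Commutator relation}
Let $\Delta:C\to C^2$ be the diagonal. A correspondence $c$ over $C$ with kernel $V\otimes V'$ has a Gysin image $\Delta_!c$ over $C^2$ with kernel $V\boxtimes V'$. It is defined using fusion and the map $\Delta_*k\langle-2\rangle\to k$.

\begin{thm}\label{thm:comm}
The algebra $A/\hbar A$ is commutative. For $a\in A(V)$ and $b\in A(V')$, put $\{a,b\}=\hbar^{-1}(ab-ba)$. Then, as correspondences over $C$ and $C^2$ respectively,
\[
\Delta^*(a_1b_2)=ab,\qquad a_1b_2-b_2a_1=\Delta_!\{a,b\}.
\]
\end{thm}

\begin{proof}
The first identity follows from proper base change and fusion. It holds for every family of curves.

Let $\mathcal C\to S$ be a smooth curve with a section $i$, and let $\mathcal N$ be the normal bundle of $i$. After base change to $\mathcal C$, the curve has two sections, which meet along $i(S)$. Away from $i(S)$, both $a_1b_2$ and $b_2a_1$ are the external product of $a$ and $b$. There is no sign, because $a$ and $b$ are even. Since $L^+\cX$ is smooth over the base, we have $i^!k=k\langle-2\rangle$ on it. The localization triangle therefore gives a correspondence $c$ over $S$ with
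\[
a_1b_2-b_2a_1=i_!c.
\]
Restricting this along $i$, we get
\begin{equation}\label{eq:selfint}
ab-ba=c_1(\mathcal N)\,c.
\end{equation}
For $\mathcal C=[\mathbb A^1/\Gm]$, this shows that $ab-ba$ is divisible by $\hbar$. For a general family, it then shows that $c_1(\mathcal N)$ kills $c-\{a,b\}$. It remains to embed $C\times C\to C$ in a family for which multiplication by $c_1(\mathcal N)$ is injective.

Take $S=C\times[\mathbb A^1/\Gm]$. Let $\mathcal C$ be the quotient by $\Gm$ of the deformation to the normal cone of $\Delta$. Over the open substack $C\subset S$, this is $C\times C$ with the diagonal section. The bundle $\mathcal N$ is $T_C$ twisted by a character of weight $\pm1$. Hence the complement $S'$ of its zero section is the total space of a line bundle over $C$.

Write $R(S)$ for the graded space of correspondences over $S$ with kernel $V\otimes V'$. Over a geometric point this space is $A(V\otimes V')/\hbar$, by Lemma \ref{lem:pure} and the Gysin sequence. Each of its elements extends over $S'$, because it lifts to $A(V\otimes V')$. The Leray--Hirsch theorem gives
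\[
R(S')=H^*(C)\otimes A(V\otimes V')/\hbar .
\]
All these classes extend to $S$, so $R(S)\to R(S')$ is surjective. By the Gysin sequence of the $\Gm$-torsor $S'\to S$, multiplication by $c_1(\mathcal N)$ is injective on $R(S)$. Thus $c=\{a,b\}$. Restriction to $C\subset S$ finishes the proof.
\end{proof}

\subsection{The current algebra}
We will need subalgebras of $A$ as well, so we axiomatize. A \emph{quantization} is a $k[\hbar]$-algebra $A$ with an action of $W$ such that:
\begin{itemize}
\item $A$ is a direct sum of irreducible Weil local systems;
\item $\hbar$ is a non-zero-divisor and spans a copy of $k(-1)$;
\item $A/\hbar A$ is commutative.
\end{itemize}
Hamiltonians, $M^\sigma$ and regularity are defined as in the introduction.

Give a class in $H^*(C,A)(1)$ the parity of its degree on $C$. The cup product and the bracket of $A$ together define a bracket on this space.

\begin{defn}
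The \emph{current algebra} $\cU$ is the superalgebra generated by symbols $[u]$, linear in $u\in H^*(C,A)(1)$, subject to the following relations.
\begin{itemize}
\item[(U1)] $[u][v]-(-1)^{|u||v|}[v][u]=[\{u,v\}]$.
\item[(U2)] If $w\in H^*(C,A\otimes A)$ and $\Delta_!w=\sum_ju_j\otimes v_j$, then $\sum_j[u_j][v_j]=[\operatorname{mult}(w)]$.
\item[(U3)] $[\hbar u]=(2-2g)[\xi u]$, and $[\alpha\cdot1]=\int_C\alpha$ for $\alpha\in H^*(C)$.
\end{itemize}
A \emph{twisted trace} is a linear form $\tau$ on $\cU$ such that $\tau([u]P)=(-1)^{|u||P|}\tau(P[Fu])$ for all homogeneous $u$ and $P$.
\end{defn}

In terms of the supercommutator, a twisted trace satisfies
\begin{equation}\label{eq:recursion}
\tau\bigl([(1-F)u]\,P\bigr)=-\tau\bigl(\bigl[[Fu],P\bigr]\bigr).
\end{equation}
A Hamiltonian $h$ is a Frobenius-invariant class in $H^0(C,A)(1)$. Given $\tau$, we set
\[
\vol(h_1,\dots,h_r)=\tau([h_1]\cdots[h_r]).
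\]

\subsection{Geometric twisted traces}\label{sec:geomtraces}

\subsubsection{Geometric periods}
A Hecke eigensheaf is a Weil complex $\LL$ on $\Bun_G$ with isomorphisms
\[
\rh_*(\IC_\bV\otimes\lh^*\LL)\cong\LL\boxtimes\bV_\sigma
\]
that are functorial in $\bV$ and compatible with convolution, fusion and permutation of legs. Put $\cP=H^*_c(\operatorname{Map}(C,\cX),\LL)$.

By adjunction we have maps $\rh^*(\LL\boxtimes\bV_\sigma)\to\IC_\bV\otimes\lh^*\LL$. We pull them back to the global Hecke stack of $\cX$. Let $c$ be a correspondence supported on $Z$, and let $Z^{\mathrm{glob}}$ be the preimage of $Z$ in that stack. Both projections from $Z^{\mathrm{glob}}$ are proper, so we get a map
\begin{equation}\label{eq:operator}
H^*(C^r,\bV_\sigma)\otimes\cP\xrightarrow{\rh^*}
H^*_c(Z^{\mathrm{glob}},\IC_\bV\otimes\lh^*\LL)\xrightarrow{\ c\ }
H^*(C^r)\otimes\cP\xrightarrow{\int}\cP .
\end{equation}
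For $r=1$ this defines operators $[u]$ on $\cP$.

In setting (P) we make a standing convergence assumption. Each degree of $\cP$ is finite-dimensional, and the alternating sums below converge absolutely under a fixed isomorphism $k\cong\mathbb C$.

\begin{prop}\label{prop:P}
The operators $[u]$ define an action of $\cU$ on $\cP$, and $\tau(P)=\str(FP\mid\cP)$ is a twisted trace.
\end{prop}

\begin{proof}
By compatibility with convolution, the map \eqref{eq:operator} for $a_1b_2$ is the composite of the maps for $a$ and $b$. Relations (U1) and (U2) therefore follow from the two identities of Theorem \ref{thm:comm} and the projection formula for $\Delta$. Relation (U3) holds because $\hbar$ pulls back to $c_1(T_C)$ and $1\in A$ is the identity correspondence.

Lemma \ref{lem:pure} gives $F[u]F^{-1}=[Fu]$. The twisted trace identity is then the cyclicity of the supertrace, applied degree by degree.
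\end{proof}

\subsubsection{Special cycles on Shtukas}
An iterated Shtuka is a chain of modifications $\mathcal E_0\dashrightarrow\cdots\dashrightarrow\mathcal E_r$ with an isomorphism $\mathcal E_0\cong\operatorname{Frob}(\mathcal E_r)$. Let $p:\Sht_G\to C^r$ be the map recording the legs.

By an \emph{eigenform with parameter $\sigma$} we mean a system of morphisms $\bV_\sigma\to p_!\IC_\bV$, for all $r$ and $\bV\in\Rep(\Gc^r)$, which is functorial in $\bV$ and compatible with fusion, permutations and partial Frobenius maps. For $r=0$ it is a compactly supported function $f$.

Suppose that $G$ is semisimple, that $\sigma$ is irreducible, and that the characteristic satisfies the mild assumptions of \cite{AGKRRV1}. Then every cusp form with parameter $\sigma$ extends to such a system. Indeed, the complexes $p_!\IC_\bV$, with all these structures, come from a quasi-coherent complex on the stack of Weil local systems \cite{AGKRRV2}. The point $\sigma$ forms a connected component $\mathbb B\!\operatorname{Aut}(\sigma)$ of that stack, with $\operatorname{Aut}(\sigma)$ finite \cite[\S24]{AGKRRV1}.

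Now let $H\subset G$ and $Y=0$. The map $\Sht_H\to\Sht_G$ is finite \cite{Yun}. The map from $\Sht_H$ to the truncated local Hecke stack is smooth, and it pulls $\lh^!k$ back to the relative dualizing complex $\omega$ of $p_H:\Sht_H\to C^r$ \cite[\S2]{VLaf}. A correspondence $c$ of degree $d$ therefore gives a morphism
\begin{equation}\label{eq:cycleclass}
\bV_\sigma\longrightarrow p_!\IC_\bV\longrightarrow p_{H!}(\IC_\bV|_{\Sht_H})\xrightarrow{\ c\ }p_{H!}\,\omega\langle d\rangle\longrightarrow k\langle d\rangle .
\end{equation}
This is the $f$-isotypic class of the special cycle. Given $u_i\in H^*(C,V_{i,\sigma})$ and $a^{(i)}\in A(V_i)$, take $c=a^{(1)}_1\cdots a^{(r)}_r$. Define $\tau([u_1\otimes a^{(1)}]\cdots[u_r\otimes a^{(r)}])$ by applying \eqref{eq:cycleclass} to $u_1\boxtimes\dots\boxtimes u_r$ and integrating over $C^r$.

\begin{prop}\label{prop:S}
This defines a twisted trace on $\cU$.
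\end{prop}

\begin{proof}
Compose the identities of Theorem \ref{thm:comm} on both sides with correspondences at the other legs. As in Proposition \ref{prop:P}, this shows that $\tau$ respects (U1)--(U3).

On the iterated version of $\Sht_H$, the complex $\omega$ is the tensor product of the pullbacks of $\lh^!k$ from the $r$ legs. The morphism \eqref{eq:cycleclass} can be computed there from the tensor product of the maps $a^{(i)}:\IC_{V_i}\to\lh^!k\langle d_i\rangle$.

The partial Frobenius map applies Frobenius to the last modification and moves it to the front. It is a universal homeomorphism and commutes with $\Sht_H\to\Sht_G$. On the product of the local Hecke stacks, it induces Frobenius on one factor and a cyclic permutation \cite[\S3]{VLaf}. On the locus where that leg has type $\mu$, its degree is $q^{1+\dim\Gr_H^\mu}$, the same as on the local model. So it is compatible with the tensor decomposition of $\omega$. The $a^{(i)}$ are defined over $\Fq$, and the eigenform is compatible with partial Frobenius. Since integration is invariant under a universal homeomorphism, we get $\tau([u]P)=(-1)^{|u||P|}\tau(P[Fu])$.
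\end{proof}

\subsection{Main result: a general formulation}

\begin{thm}\label{thm:general}
Let $A$ be a quantization satisfying the conditions of Definition \ref{def:regular}.
\begin{enumerate}
\item The space of twisted traces on $\cU$ has dimension at most $|M^\sigma|$.
\item For each twisted trace there are constants $c_x$ such that \eqref{eq:main} holds for all $r$ and all Hamiltonians.
\end{enumerate}
\end{thm}

By Propositions \ref{prop:P} and \ref{prop:S}, this implies Theorem \ref{thm:hessian}. The proof occupies \S\ref{sec:calc}.

\section{Calculating twisted traces}\label{sec:calc}

Throughout this section $A$ is as in Theorem \ref{thm:general}, and $\tau$ is a twisted trace.

\subsection{The weight filtration}
Let $T\subset A$ be the sum of the non-trivial irreducible subrepresentations of $W$. It contains $\hbar$. Hence $I=TA$ is a two-sided ideal with $I^n=T^nA$, and
\[
A/I=\mathcal O(M^\sigma)=\prod_{x\in M^\sigma}ke_x .
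\]
Put $\Fil^nA=\sum_{j\ge0}\hbar^jI^{n-2j}$, where $I^m=A$ for $m\le0$. This filtration is multiplicative, and the Leibniz rule gives
\begin{equation}\label{eq:filbracket}
\{\Fil^m,\Fil^n\}\subset\Fil^{m+n-2},\qquad\{A,\Fil^n\}\subset\Fil^{n-1}.
\end{equation}
We have $\gr^1A=\bigoplus_x\m_x/\m_x^2$. This space is generated over $A/I$ by the image of $T$, so it has no trivial constituent. Thus $F$ has no eigenvalue $1$ on $H^2(C,\m_x/\m_x^2)(1)$. Combining this with Poincar\'e duality for $\sT_x$ and with regularity, we find that
\begin{equation}\label{eq:invertible}
1-F\text{ is invertible on }H^0(C,\sT_x),\ H^2(C,\sT_x)\text{ and }H^*(C,N_x).
\end{equation}

Assign the \emph{weight} $n+d-2$ to $[u]$ for $u\in H^d(C,\Fil^nA)$. Let $\cU^{\ge w}$ be the span of the products of total weight at least $w$. Call $[u]$ \emph{basic} if either $u\in H^d(C,A)$, counted with weight $d-2$, or $u\in H^d(C,T)$, counted with weight $d-1$.

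The space $\cU^{\ge w}$ is spanned by products of basic elements of total weight at least $w$. To see this, note that $\Fil^nA$ is a quotient of a sum of terms $\hbar^jT^{\otimes m}\otimes A$ with $2j+m\ge n$. By semisimplicity, this surjection remains surjective on cohomology. Now apply (U3) and (U2). Both preserve the total weight, since $\xi$ and $\Delta_!$ raise the cohomological degree by $2$.

\begin{lemma}\label{lem:vanish}
Every twisted trace vanishes on $\cU^{\ge1}$.
\end{lemma}

\begin{proof}
We induct on the number of factors in a product of basic elements of positive total weight. Some factor has positive weight, so it is $[u]$ with $u\in H^2(C,T)$. By the twisted trace identity, we may assume that it is the first factor.

The space $H^2(C,T)(1)$ consists of the geometric coinvariants of $T$. The operator $1-F$ is invertible on it, because $T$ has no trivial constituent. By \eqref{eq:recursion} and (U1), the trace of our product is thus a sum of traces of shorter products. In each of them $[u]$ is deleted, and one other factor $[v]$ is replaced by $[\{u',v\}]$ with $u'\in H^2(C,T)$.

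This bracket vanishes unless $v$ has degree $0$ on $C$. In that case $[u]$ and $[v]$ have total weight at most $0$, while $\{u',v\}\in H^2(C,A)$ gives a basic element of weight $0$. So the shorter product still has positive weight, and its trace vanishes by induction.
\end{proof}

Consequently $\tau$ induces a twisted trace on $\gr\cU$, concentrated in weight $0$.

\subsection{The associated graded algebra}
Each $u\in H^d(C,\gr^nA)$ defines an element $[u]\in\gr^{n+d-2}\cU$. By semisimplicity and \eqref{eq:filbracket}, these elements satisfy the graded forms of (U1)--(U3). Those with $n\le1$ generate $\gr\cU$, and those with $n=0$ are supercentral.

\begin{lemma}\label{lem:idem}
The elements $p_x=[\xi e_x]$ are orthogonal central idempotents of $\gr\cU$ with sum $1$. We have $[\alpha e_x]=0$ for $\alpha\in H^{\le1}(C)$, and $[e_xu]=p_x[u]$ for all $u$.
\end{lemma}

\begin{proof}
The first claim follows from (U2), (U3) and $\Delta_!\xi=\xi\otimes\xi$.

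For $\alpha\in H^1(C)$ we have $\Delta_!\alpha=\alpha\otimes\xi+\xi\otimes\alpha$. Applying (U2) to $\alpha\cdot e_x\otimes e_x$ gives $(1-2p_x)[\alpha e_x]=0$. Since $(1-2p_x)^2=1$, we get $[\alpha e_x]=0$. The same argument then works for $\alpha=1$, because the additional terms of $\Delta_!1$ lie in $H^1\otimes H^1$ and contribute zero.

Finally, $\Delta_!(e_x\otimes u)$ is $\xi e_x\otimes u$ plus terms whose first factor lies in $H^{\le1}(C)e_x$. This gives the last claim.
\end{proof}

For $u,v\in H^*(C,\m_x/\m_x^2)(1)$, relation (U1) now reads
\[
\bigl[[u],[v]\bigr]=\omega_x(u,v)\,p_x,\qquad\omega_x(u,v)=\int_C\{u,v\}(x).
\]
In particular, $H^*(C,N_x)$ is supercentral. By \eqref{eq:recursion} and \eqref{eq:invertible}, every twisted trace on $\gr\cU$ vanishes on the ideal that it generates.

Let $\cW_x$ be the superalgebra generated by $H^*(C,\sT_x)$ with the relations $[u,v]=\omega_x(u,v)$. We have shown that a twisted trace on $\gr\cU$ gives a twisted trace $\tau_x$ on each $\cW_x$, and that the $\tau_x$ determine it.

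Now let $h$ be a Hamiltonian. It lies in $T\subset\Fil^1A$. Its image in $(\gr^1A)(1)$ is $W$-invariant, hence zero by \eqref{eq:invertible}. So $h\in\Fil^2A$, and $[h]$ has weight $0$. The space $\gr^2A$ is spanned by symmetrized products of elements of $\gr^1A$ and by the $\hbar e_x$. By semisimplicity we can write
\begin{equation}\label{eq:taylor}
h\equiv\sum_x\bigl(\operatorname{mult}(Q_x)+b_x(h)\,\hbar e_x\bigr)\pmod{\Fil^3A},
\end{equation}
where each $Q_x\in(\m_x/\m_x^2)^{\otimes2}(1)$ is an invariant symmetric tensor. If this expression is not unique, any choice will do. By (U2) and (U3),
\begin{equation}\label{eq:hsymbol}
p_x[h]=\Delta_!Q_x+(2-2g)\,b_x(h)\,p_x\qquad\text{in }\gr^0\cU .
\end{equation}
Here $\Delta_!Q_x$ is a supersymmetric quadratic expression in the generators. By (U1), its commutator with $u\in H^*(C,\sT_x)$ is $E_x(h)u$.

\subsection{Twisted traces on Weyl algebras}\label{sec:weyl}
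Fix $x$ and drop it from the notation. Put $\bH=H^*(C,\sT)$. The form $\omega$ is non-degenerate on $\bH$, and $\cW$ is graded with $\bH^i$ in weight $i-1$.

Let $\Gamma$ be the formal completion at $1$ of the group $\mathrm{GL}(\bH^0)\times\mathrm O(\bH^1)$ of degree-preserving isometries. By \eqref{eq:invertible}, the denominator of $L$ is a unit on $\Gamma$. The numerator is either zero or, up to a constant, the square of a character of a spin module. So $L$ has a square root on $\Gamma$.

For $E\in\operatorname{Lie}\Gamma$, there is a unique supersymmetric quadratic element $\widehat E\in\cW$ with $[\widehat E,u]=Eu$. The map $E\mapsto\widehat E$ is a homomorphism of Lie algebras. It exponentiates formally to a homomorphism $\gamma\mapsto\widehat\gamma$.

\begin{lemma}\label{lem:weyl}
The twisted traces on $\cW$ form a space of dimension at most $1$, and they are concentrated in weight $0$. Each of them satisfies $\tau(\widehat\gamma)=c\sqrt L(\gamma)$ for a constant $c$.
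\end{lemma}

\begin{proof}
Let $\bH''\subset\bH^1$ be the generalized eigenspace of $F$ for the eigenvalue $1$, and let $\bH'$ be its orthogonal complement in $\bH$. The recursion \eqref{eq:recursion} removes generators in $\bH'$ from a monomial without changing its weight or parity. So $\tau$ is determined by its restriction to the Clifford algebra of $\bH''$, which has weight $0$.

On that algebra $F$ is unipotent, so it is conjugation by an even unit. Twisted traces on it therefore correspond to supertraces. In an orthonormal basis, every monomial other than the top one is a supercommutator. This proves the first assertion. It also shows that $\tau$ has the parity of $\dim\bH''$.

If $\dim\bH''$ is odd, then $\tau(\widehat\gamma)=0$. Also $L=0$, because the parity of the multiplicity of the eigenvalue $1$ is constant on each component of an orthogonal group.

Suppose that $\dim\bH''$ is even. Let $\gamma$ be the universal point of $\Gamma$, and work over an algebraic closure of the fraction field of $\mathcal O(\Gamma)$. Then $F\gamma$ is regular semisimple and has no eigenvalue $1$. The form $\tau_\gamma(P)=\tau(\widehat\gamma P)$ is a trace twisted by $F\gamma$. We claim that
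\begin{equation}\label{eq:wick}
\tau_\gamma(\widehat E)=\tfrac12\str\bigl(F\gamma E\,(1-F\gamma)^{-1}\mid\bH\bigr)\,\tau_\gamma(1).
\end{equation}
Both sides are linear in $E$ and invariant under conjugation by $F\gamma$. So we may assume that $E$ is diagonal in an eigenbasis of $F\gamma$. It suffices to treat $E=\operatorname{diag}(1,-1)$ on a dual pair of eigenvectors, with eigenvalues $z$ and $z^{-1}$. In this case \eqref{eq:recursion} gives
\[
\tau_\gamma(\widehat E)=\pm\frac{1+z}{2(1-z)}\,\tau_\gamma(1),
\]
with the plus sign for an even pair and the minus sign for an odd pair. This is \eqref{eq:wick}.

The left side of \eqref{eq:wick} is the derivative of $\tau(\widehat\gamma)$ along the left-invariant vector field $E$. The supertrace on the right is the derivative of $\log L$ along the same field. Hence $\tau(\widehat\gamma)/\sqrt L(\gamma)$ is constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
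For (1), it suffices by Lemma \ref{lem:weyl} to show that $\tau=0$ if all $\tau_x$ vanish. In that case $\tau$ vanishes on $\cU^{\ge0}$. Suppose that it vanishes on $\cU^{\ge w+1}$ for some $w<0$. Then it induces a twisted trace on $\gr\cU$ concentrated in weight $w$. By Lemma \ref{lem:weyl} this trace is zero, so $\tau$ vanishes on $\cU^{\ge w}$. Since the filtration is exhaustive, $\tau=0$.

For (2), each $[h_i]$ has weight $0$, so by Lemma \ref{lem:vanish} we may compute in $\gr^0\cU$. By \eqref{eq:hsymbol},
\[
\tau\bigl(e^{t_1[h_1]}\cdots e^{t_r[h_r]}\bigr)
=\sum_xe^{(2-2g)\sum_ib_x(h_i)t_i}\,
\tau_x\Bigl(e^{t_1\widehat{E_x(h_1)}}\cdots e^{t_r\widehat{E_x(h_r)}}\Bigr).
\]
Apply Lemma \ref{lem:weyl} to each $\tau_x$ and take the coefficient of $t_1\cdots t_r$. This gives \eqref{eq:main}, with constants satisfying
\begin{equation}\label{eq:cx}
\tau(p_x)=c_x\sqrt{L_x}(1).
\end{equation}
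\qed

\section{Langlands dual description of eigenweights}

In this section $G$ is semisimple, $H\subset G$, and $\sigma$ is irreducible. The Zariski closure of the image of $\sigma$ is then reductive with finite centralizer. In particular $\gc^\sigma=0$. The irreducible constituents of each $V_\sigma$ have determinants of finite order, so $V_\sigma$ is pure of weight $0$ \cite{LLaf}. Since $H\subset G$, we also have
\begin{equation}\label{eq:invariants}
A^{\Gc}=H^*(\mathbb BH)[\hbar].
\end{equation}

\subsection{Regularity in the symplectic case}

\begin{lemma}\label{lem:smooth}
If $M$ is a smooth variety and its Poisson structure is symplectic, then $\sigma$ is regular, and $\sT_x$ is the tangent space of $M$ at $x$.
\end{lemma}

\begin{proof}
By purity, $M^\sigma$ lies in the fixed scheme $M_0$ of the grading. By \eqref{eq:invariants}, the only $\Gc$-invariant functions on $M_0$ are constants. Luna's theorem \cite{Luna} says that the quotient of $M_0^\sigma$ by the centralizer of $\sigma$ is finite over $M_0/\!/\Gc$. Hence $M^\sigma$ is finite. It is reduced, because it is the fixed scheme of a reductive group acting on a smooth variety. Finally, $N_x=0$.
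\end{proof}

\subsection{The moment map and the determinant line bundle}\label{sec:moment}
We use two consequences of the derived Satake equivalence with loop rotation \cite{BF}; see \cite[\S2]{W2} for these formulations.

First, there is a morphism $\IC_{\gc}\to\IC_{\mathrm{triv}}\langle2\rangle$ whose left and right convolutions with any $\IC_V$ differ by $\hbar$ times the action of $\gc$ on $V$. Restricting it to $\Hk_\cX$ and normalizing the sign, we get an equivariant map $\nu:\gc\to A$ of degree $2$ with
\begin{equation}\label{eq:moment}
\{\nu(Z),c\}=Z\cdot c\qquad(Z\in\gc,\ c\in A).
\end{equation}

Second, modulo $\hbar$, the first Chern class of a determinant line bundle acts on $\IC_V$ through this morphism and an invariant element of $\gc\otimes\gc$. Let $y$ be the linear combination of Chern classes for which this element is $\sum_iZ_i\otimes Z^i$, where $(Z_i)$ and $(Z^i)$ are dual bases for $\kappa$. For $G$ almost simple and $\kappa$ the form $\kappa_{\min}$ of \cite{WW}, we have $y=\pm c_1(\mathcal L_{\det})$ \cite[Proposition 5.7]{YZhu}.

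Regard $a\in A(V)$ as an equivariant map $V\to A$. For $V$ irreducible, there is then a constant $\beta_V$ with
\begin{equation}\label{eq:det}
(ya)(w)=\sum_i\nu(Z_i)\,a(Z^iw)+\beta_V\,\hbar\,a(w)\qquad(w\in V).
\end{equation}

\subsection{Proof of Theorem \ref{thm:middle}}
Put $h=(ya)(v)$. In terms of the twisted trace of Proposition \ref{prop:S},
\[
\vol_r=\tau([h]^r),\qquad\deg_r=\tau([\xi a(v)]^r).
\]
We will apply Theorem \ref{thm:general} to a subalgebra of $A$.

\subsubsection{The subalgebra}
On $\Gr_H^\mu$, the complex $\IC_V$ lies in degrees at most $-\dim\Gr_G^\mu$, and the dualizing complex lies in degree $-2\dim\Gr_H^\mu$. So \eqref{eq:tempered} implies that $A$ vanishes in negative degrees. In particular, the bracket of two elements of degree $0$ is zero.

Let $B\subset A$ be the $k[\hbar]$-subalgebra generated by $a(V)$, $a'(V^*)$ and $\nu(\gc)$. By \eqref{eq:moment} it is closed under the bracket, so it is a quantization. By \eqref{eq:det} it contains $h$. The trace $\tau$ pulls back to the current algebra of $B$. The scheme $M_B=\Spec B/\hbar B$ is a closed subscheme of $V^*\times V\times\gc^*$.

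\subsubsection{Regularity}
By purity, $M_B^\sigma$ is a closed subscheme of the plane $\{(s\lambda,s'v,0)\}$. By \eqref{eq:invariants}, every $\Gc$-invariant polynomial on $V^*\times V$ is constant on $M_B$. Since $a$ is non-degenerate, $ss'$ is a non-zero constant on $M_B^\sigma$.

The stabilizer of $\lambda$ lies in no proper parabolic subgroup, so $\lambda$ is not in the null cone \cite{Kempf}. Hence some invariant polynomial, homogeneous of degree $m>0$, does not vanish at $\lambda$. It follows that $s^m$ is also constant on $M_B^\sigma$. As $s$ is invertible, $M_B^\sigma$ is finite and reduced. Write $s_x$ for the value of $s$ at $x$.

The local system $(\m_x/\m_x^2)(1)$ is a quotient of $(V\oplus V^*)_\sigma(1)\oplus\gc_\sigma$. Its $H^1$ has odd weights, and its $H^0$ has no Frobenius invariants because $\gc^\sigma=0$. Thus $\sigma$ is regular for $B$.

\subsubsection{The Hessian}
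Let $\gc_0$ be the common annihilator of $\lambda$ and $v$. It is the Lie algebra of the stabilizer of each $x\in M_B^\sigma$. At such a point, the only non-zero brackets of generators are the pairings \eqref{eq:moment} of $\nu(\gc)$ with the generators of degree $0$. Therefore
\[
\sT_x=(\gc/\gc_0)\oplus(\gc/\gc_0)^*(1).
\]
By \eqref{eq:moment} and \eqref{eq:det},
\[
\{h,\nu(Z)\}=-Z\cdot h\equiv-\sum_i\nu(Z_i)\,a(Z^iZv)\equiv-s_x\,\nu(EZ)\pmod{\hbar,\ \m_x^2}.
\]
Hence $E_x(h)=s_xE'$, where $E'=(-E)\oplus E^t$.

Next, $\langle\lambda,Zv\rangle=0$ for all $Z\in\gc$, because $\gc^\sigma=0$. So both factors of each product $\nu(Z_i)a(Z^iv)$ vanish at $x$. Symmetrizing these products by means of \eqref{eq:moment}, we find that $b_x(h)=s_xb$. Here $b=\beta_V+\frac12C_V$, and $C_V$ is the Casimir eigenvalue of $V$.

\subsubsection{Conclusion}
Put $\Phi(t)=e^{(2-2g)bt}\sqrt{L_x}(e^{tE'})$. We may choose the square roots so that this does not depend on $x$. Theorem \ref{thm:general} and \eqref{eq:cx} give
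\[
\vol_r=\Bigl(\sum_xc_xs_x^r\Bigr)\Phi^{(r)}(0),\qquad
\deg_r=\Bigl(\sum_xc_xs_x^r\Bigr)\Phi(0).
\]
By purity, $\Phi(0)\ne0$.

By Poincar\'e duality, the two summands of $\sT_x$ contribute the same factor to $L_x(e^{tE'})$, up to a constant and a factor $e^{\pm(2g-2)t\operatorname{tr}E}$. The endomorphism $E$ kills $\gc_0$. It is self-adjoint for $\kappa$, since $\langle\lambda,[Z,Z']v\rangle=0$. It follows that, for some constant $\beta$,
\[
\frac{\Phi(t)}{\Phi(0)}=e^{-(g-1)\beta t}\prod_\epsilon\frac{L(1-\epsilon t/\log q,\gc_\epsilon)}{L(1,\gc_\epsilon)}.
\]
The substitution $t=-s\log q$ proves the theorem. \qed

\section{Examples}

\subsection{Known formulas}

\subsubsection{The volume of Shtukas}
Take $G$ trivial, $H$ semisimple, $Y=0$ and $\LL=k$. Then $M$ is the regular centralizer of $\check H$, which is smooth and symplectic \cite{BFM}. The fixed points are indexed by the center of $\check H$. At each of them $\sT_x=\mathbb V(1)\oplus\mathbb V^*$, where $\mathbb V=\bigoplus_ik(-d_i)$ is the Gross motive.

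A local volume datum of degree $2$ in the sense of \cite{WW} gives a Hamiltonian. Its Hessian preserves the two summands of $\sT_x$, because they have different weights. So $\sqrt{L_x}(e^{tE})$ is an exponential factor times $\prod_i\zeta_C(d_i+\epsilon_it/\log q)$, where the $-\epsilon_i$ are the eigenvalues of $E$ on $\mathbb V^*$. This is the shape of the main formula of \cite{WW}.

\subsubsection{Central derivatives}
Suppose that $M$ is a symplectic representation $S$ of $\Gc$, with linear functions in degree $1$. To pair two isotypic cycles, apply setting (S) to $H\times H\subset G\times G$. The Hamiltonian is the invariant pairing between the two copies of $S$. The only fixed point is the origin, and the Hessian has two opposite eigenvalues $\pm\epsilon$. By the functional equation, $\sqrt{L_x}(e^{tE})$ is a multiple of the completed $L$-function of $S_\sigma$ at $\frac12+\epsilon t/\log q$. This is the shape of the formulas of \cite{LW,W1}.

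\subsection{Tempered hyperspherical varieties}
Suppose that $M=\Gc\times^{\Gc_X}(S\oplus\gc_X^\perp)$, with $S$ a symplectic representation of $\Gc_X$, as \cite{BZSV} predicts for tempered $X$. For irreducible $\sigma$, the fixed points are the points of $(\Gc/\Gc_X)^\sigma$, and
\[
\sT_x=(\gc/\gc_X)\oplus S(\tfrac12)\oplus(\gc/\gc_X)^*(1).
\]
So a single formula \eqref{eq:main} mixes derivatives of $L(s,S)$ at $s=\frac12$ with derivatives of $L(s,\gc/\gc_X)$ at $s=1$.

\subsection{Middle-dimensional cycles}\label{sec:exmid}
Let $\mu$ be minuscule for $G$, with equality in \eqref{eq:tempered}. Let $a$ and $a'$ be the fundamental classes of $\Gr_H^\mu$ and $\Gr_H^{-\mu}$. The fiber over the base point of the convolution map for $G$ is $\Gr_G^\mu$, and its normal bundle is the cotangent bundle. The same holds for $H$. By the excess intersection formula, $aa'$ on the invariant line of $V\otimes V^*$ is, up to sign, the self-intersection number of $\Gr_H^\mu$ in $\Gr_G^\mu$.

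Suppose that the image of $\sigma$ is Zariski dense in a subgroup $\Gc_X$, and that $\gc/\gc_X$ is an irreducible representation of $\Gc_X$. Then $E$ vanishes on $\gc_X$ and acts on the quotient by a scalar $\epsilon$. Since $\operatorname{tr}E=C_V$, we have
\[
\epsilon=\frac{C_V}{\dim(\gc/\gc_X)}.
\]

The table lists three cases. In each of them $G$ is adjoint, the characteristic is odd, $n\ge2$ and $0<m<n$. The form $\kappa$ is normalized so that roots have square length $2$.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c|c|c}
G&\text{type of }H&\Gr_H^\mu\subset\Gr_G^\mu&\text{self-int.}&\Gc_X&\gc/\gc_X&\epsilon\\\hline
\mathrm{PGL}_{2n}&\mathrm{GL}_n\times\mathrm{GL}_n&\Gr(m,n)^2\subset\Gr(2m,2n)&\binom nm&\mathrm{Sp}_{2n}&\wedge^2_0&\frac{2m(n-m)}{n(n-1)}\\
\mathrm{PSO}_{2n+2}&\mathrm{SO}_{n+2}\times\mathrm{SO}_n&Q_n\subset Q_{2n}&2&\mathrm{Spin}_{2n+1}&\mathrm{Std}&1\\
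E_6&A_5\times A_1&\Gr(2,6)\subset E_6/P_1&3&F_4&\mathbf{26}&\frac23
\end{array}
\]
Here $Q_n$ is the quadric of dimension $n$, and $\wedge^2_0$ is the primitive part of the exterior square.

These are quasi-split symmetric pairs. So the generic stabilizer of $\mathfrak h$ on $\mathfrak g/\mathfrak h$ is abelian, and \eqref{eq:tempered} holds by the criterion of Benoist--Kobayashi \cite{BK}.

The self-intersection numbers are found as follows. In the first row, the normal bundle is $\operatorname{Hom}(\mathcal S_1,\mathcal Q_2)\oplus\operatorname{Hom}(\mathcal S_2,\mathcal Q_1)$, where $\mathcal S_i$ and $\mathcal Q_i$ are the tautological bundles. The Euler class of the first summand is the diagonal, on which the second summand is the tangent bundle. In the second row, $Q_n$ is a linear section. In the last row, $\Gr(2,6)$ is a fixed component of an inner involution, and the other component $\mathbb P^5\times\mathbb P^1$ has less than half the dimension. By the $G$-signature theorem, the self-intersection number is the signature of $E_6/P_1$, which is $3$.

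In each row $V^{\Gc_X}$ is a line. Theorem \ref{thm:middle} therefore gives, for every $r$,
\[
\vol_r=\deg_r\cdot\Bigl(\frac{-1}{\log q}\frac d{ds}\Bigr)^r\Big|_{s=0}
\Bigl(q^{(g-1)\beta s}\,\frac{L(1+\epsilon s,\gc/\gc_X)}{L(1,\gc/\gc_X)}\Bigr).
\]

\end{document}
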